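\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\ue{{\underline e}}
\def\oe{{\overline e}}
\def\ppp{{\mathcal P}}
\def\fff{{\mathcal F}}
\def\eee{{\mathcal E}}
\def\ba{{\bar a}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title{Dirichlet environments at zero temperature\\ and the minimal spanning arborescence of $\Z^d$\\[2mm]
\large Environnements de Dirichlet à température nulle\\ et arborescence couvrante minimale de $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
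When the parameter of a Dirichlet environment tends to $0$, the spanning tree of the Markov chain becomes the minimal spanning arborescence for independent exponential costs. We show that this arborescence comes from a uniform spanning tree on a random quotient of the graph. We deduce that it has an infinite volume limit on every transient graph, and also on $\Z^2$, where the loop-contracting random walk turns out to be transient. On $\Z^d$, $d\ge2$, all its trees have one end. There is a single tree if $d=2$, and there are infinitely many if $d\ge5$. The last statement also holds for every positive value of the parameter.

\medskip
\noindent{\bf Résumé.} Lorsque le paramètre d'un environnement de Dirichlet tend vers $0$, l'arbre couvrant de la chaîne devient l'arborescence couvrante minimale. Nous la représentons par un arbre couvrant uniforme sur un quotient aléatoire du graphe. Sa limite en volume infini existe sur tout graphe transient et sur $\Z^2$. Sur $\Z^d$, $d\ge 2$, chacun de ses arbres a un seul bout; il y a un seul arbre si $d=2$, et une infinité si $d\ge5$.
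\end{abstract}

\section*{Version française abrégée}

On munit les arêtes orientées d'un graphe de coûts exponentiels indépendants, et on cherche l'arbre couvrant de coût minimal d'un ensemble fini $U$, orienté vers l'extérieur de $U$. L'algorithme de Chu, Liu et Edmonds le construit en contractant des cycles. Il aboutit à une partition de $U$ en blocs, que nous appelons étangs, chacun muni d'une arête de sortie. Sachant les étangs, ces arêtes forment un arbre couvrant uniforme du graphe quotient (proposition 2.1).

Un argument de martingale montre que l'étang d'un point reste borné quand $U$ croît, dès que la résistance moyenne du quotient reste bornée (proposition 3.1). C'est immédiat sur un graphe transient. Dans $\Z^2$, chaque grand étang fait baisser la résistivité du quotient, et une somme télescopique permet de conclure (proposition 4.1). La géométrie de la limite s'obtient ensuite par la théorie des forêts uniformes et par une inégalité de Sobolev. Le nombre d'arbres en dimensions $3$ et $4$ n'est pas déterminé.

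\section{Introduction}

A Markov chain in a Dirichlet environment carries a random spanning tree, the one produced by Wilson's algorithm \cite{W}. Sabot \cite{S1} expressed the averaged probabilities of these trees as hypergeometric integrals. The exact structure of the model later gave the transience of the walk in dimension $d\ge3$ \cite{S2}, and many other results (cf.\ \cite{ST}). This text is about the geometry of the trees in infinite volume. We are mainly interested in the limit of strongest disorder, where the tree is the solution of an optimization problem. We prove that the solution has an infinite volume limit on $\Z^d$ for all $d\ge2$, and that it splits into infinitely many trees for $d\ge5$.

Let $G=(V,E)$ be an infinite, connected, locally finite graph. Each edge is present in $E$ with both orientations, and $e\in E$ goes from $\ue$ to $\oe$. For a finite set $U\subset V$, we identify the vertices of $V\setminus U$ to a cemetery point $\delta$. A \emph{directed spanning tree} of $U$ is a set of edges without cycle, made of one edge with origin $x$ for each $x\in U$.

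Let $(W_e)$ be independent Gamma variables of parameter $\alpha>0$, and let $p_e=W_e/\sum_{\underline f=\ue}W_f$. This is the Dirichlet environment of parameter $\alpha$. The tree considered in \cite{S1} has averaged law
$$
\nu_U^{(\alpha)}(T)=\E\left[\frac{\prod_{e\in T}p_e}{\det(I-P_U)}\right],
$$
where $P_U$ is the transition matrix restricted to $U$. Given the environment, the probability of $T$ is proportional to $\prod_{e\in T}W_e$. As $\alpha\to0$, the variables $-\alpha\log W_e$ converge in law to independent exponential variables $\xi_e$ of mean $1$. Hence $\nu_U^{(\alpha)}$ converges to the law of
$$
T_U=\text{the directed spanning tree of $U$ which minimizes }\sum_{e\in T}\xi_e .
$$
This is the wired \emph{minimal spanning arborescence}. It is computed by the algorithm of Chu and Liu, Edmonds, and Bock (cf.\ \cite{Ed,RS}).

\begin{definition}
We start from the partition of $U$ into singletons, all unmarked, and from the costs $\xi$. We perform the following operations as long as possible.

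i) \emph{Marking.} Choose an unmarked block $C$. Among the $b(C)$ edges leaving $C$, the one with the smallest current cost becomes the mark of $C$. This cost, denoted by $y_C$, is subtracted from the current costs of all these edges.

ii) \emph{Contraction.} If the marks of some blocks $C_1,\ldots,C_m$ form a cycle through these blocks, replace them by their union, which is a new unmarked block.

The blocks that appear at some stage are the \emph{clusters}. The final blocks are the \emph{ponds} of $U$, and their marks are the \emph{outlets}.
\end{definition}

Two operations available at the same time concern different blocks; they commute, and neither prevents the other. As for cycle popping in \cite{W}, the clusters and their marks are therefore independent of the order of the operations. The operations that build and mark a cluster $C$ are allowed in every $U\supset C$. So the event that $C$ is a cluster with a given mark does not depend on $U\supset C$, and it involves only the costs of the edges with origin in $C$. Clusters are connected, any two are nested or disjoint, and the ponds of $U$ are the maximal clusters contained in $U$.

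The tree $T_U$ is recovered as follows. It contains the outlets. If it leaves a cluster built from $C_1,\ldots,C_m$ by an edge with origin in $C_i$, then it contains the marks of the $C_j$, $j\ne i$. This tree has cost $\sum_Cy_C$, and no tree is cheaper, since every tree must leave every cluster. In particular, the restriction of $T_U$ to a pond is connected, and it is determined by the costs of the edges with origin in that pond.

The \emph{chain} from $x$ is the sequence of ponds obtained by following the outlets from the pond of $x$. It can be found by an \emph{exploration from $x$}: we mark $\{x\}$, and then always operate at the end of the path of marks issued from $x$. The exploration only looks at edges with origin in the chain. On the whole graph it is the \emph{loop-contracting random walk} of Ray and Sen \cite{RS}. We call this walk \emph{transient} if almost surely every vertex belongs to finitely many clusters.

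Ray and Sen proved that $T_U$ has an infinite volume limit on a large class of transient trees. They also proved that the limit is one-ended on nonamenable unimodular graphs, under a hypothesis which guarantees that it exists. To our knowledge, the existence of the limit was not known on $\Z^d$ for any $d\ge2$.

\begin{theorem}\label{thm1}
Suppose that simple random walk on $G$ is transient, or that $G=\Z^2$. Then the loop-contracting random walk is transient. Almost surely, $T_U$ converges as $U\uparrow V$ to a spanning forest $T$, which does not depend on the exhaustion.
\end{theorem}

\begin{theorem}\label{thm2}
On $\Z^d$, $d\geq 2$, the following holds almost surely.

i) Every tree of $T$ has one end.

ii) If $d=2$, then $T$ is a single tree.

iii) If $d\ge5$, then $T$ has infinitely many trees. For every $\alpha>0$, the same is true of the forest with law $\lim_{U\uparrow\Z^d}\nu_U^{(\alpha)}$.
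\end{theorem}

For the uniform spanning forest, which corresponds to $\alpha=\infty$, connectivity is equivalent to $d\le4$ by a theorem of Pemantle \cite{P}. For the undirected minimal spanning forest, the splitting in high dimension was predicted by Newman and Stein \cite{NS} (cf.\ \cite{LPS}). We do not determine the number of trees of $T$ for $d=3,4$, and our proofs need the costs to be exponential.

Section 4 borrows a subadditive quantity and the multiscale Poincaré inequality from quantitative homogenization \cite{AKM}. We use freely the standard facts on electrical networks and uniform spanning forests in \cite{LP}.

\section{The ponds and the uniform spanning tree}

For a partition $\ppp$ of $U$, let $U/\ppp$ be the multigraph obtained by identifying each block to a vertex and $V\setminus U$ to $\delta$. Every edge has conductance $1$. Let $t(\ppp)$ be its number of spanning trees. For a finite set $C$, we put
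$$
w(C)=\frac{\P(C\text{ is a cluster})}{b(C)} .
$$

\begin{proposition}\label{law}
The partition of $U$ into ponds equals $\ppp$ with probability $t(\ppp)\prod_{C\in\ppp}w(C)$. Given the ponds, the outlets form a uniform spanning tree of $U/\ppp$, directed towards $\delta$.
\end{proposition}

\begin{proof}
By the lack of memory of the exponential law, at every stage the current costs of the edges that have never been marked are independent exponential variables, conditionally on the past operations. When $C$ is created, no edge leaving it has been marked. So for each edge $e$ leaving $C$, the probability that $C$ is a cluster with mark $e$ is $w(C)$. These events are independent for disjoint sets $C$.

Fix $\ppp$ and a directed spanning tree $(e_C)_{C\in\ppp}$ of $U/\ppp$. They are the ponds and the outlets if and only if each $C\in\ppp$ is a cluster with mark $e_C$. This has probability $\prod_Cw(C)$, whatever the tree.
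\end{proof}

If $C$ is a pond of $U$, we denote by $R_U(C)$ the effective resistance between $C$ and $\delta$ in the quotient of $U$ by its ponds.

For any nonempty $C\subset U$, we may also run the algorithm in $U\setminus C$. Each chain then ends in $C$ or in $V\setminus U$. Let $K_U(C)$ be the effective conductance between $C$ and $\delta$, after identifying $C$ and each pond of $U\setminus C$ to a vertex, and let
$$
\lambda_U(C)=\E[K_U(C)].
$$
Finally, let $M_U(C)$ be the number of edges $e$ from $V\setminus U$ to $U$ such that $\oe\in C$, or the chain from $\oe$ in $U\setminus C$ ends in $C$.

\begin{lemma}\label{ident}
For every nonempty $C\subset U$,
\begin{gather}
\P(C\text{ is a pond of }U)=w(C)\,\lambda_U(C),\label{e1}\\
\E\big[R_U(C);\ C\text{ is a pond of }U\big]=w(C),\label{e2}\\
\E[M_U(C)]=\lambda_U(C)\le b(C).\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ppp'$ be a partition of $U\setminus C$, let $\ppp=\ppp'\cup\{C\}$, and let $K$ be the conductance between $C$ and $\delta$ in $U/\ppp$. Kirchhoff's formula gives $t(\ppp)=K\,t(\ppp')$. By Proposition \ref{law},
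$$
\P(\text{the ponds of $U$ are }\ppp)=w(C)\,K\;\P(\text{the ponds of $U\setminus C$ are }\ppp').
$$
Summing over $\ppp'$ gives (\ref{e1}). Dividing by $K$ before summing gives (\ref{e2}).

Now condition on the ponds of $U\setminus C$. By Proposition \ref{law} and Wilson's algorithm, the chain from $z$ ends in $C$ with probability $h(z)$, where $h$ is harmonic on the quotient, equal to $1$ on $C$ and to $0$ at $\delta$. The conditional mean of $M_U(C)$ is the sum of $h(\oe)$ over the edges $e$ entering $U$. This is the current into $\delta$, which is $K_U(C)$. It is also the current out of $C$, so it is at most $b(C)$.
\end{proof}

Identity (\ref{e3}) equates a mean flux into $C$ with a mean flux out of $C$. It plays here the role of the time reversal property of Dirichlet environments \cite{S2}.

\section{The pond of a vertex}

\begin{proposition}\label{crit}
If $\sum_{C\ni x}w(C)<\infty$, then almost surely $x$ belongs to finitely many clusters.
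\end{proposition}

\begin{proof}
Fix $U\ni x$, and let $\{x\}=C_0\subset C_1\subset\cdots\subset C_N$ be the clusters that contain $x$ and are contained in $U$. The exploration from $x$ creates them one after the other, and $C_N$ is the pond of $x$.

For $k<N$, the set $C_{k+1}\setminus C_k$ is a union of clusters whose marks lead into $C_k$. These clusters are thus ponds of $U\setminus C_k$, and the other ponds of $U\setminus C_k$ are those of $U\setminus C_{k+1}$. It follows that $M_U(C_{k+1})=M_U(C_k)$. Hence $M_U(C_k)=M_U(\{x\})$ for all $k\le N$.

When $C_k$ is created, the exploration has only looked at edges with origin in $C_k$, whereas $M_U(C_k)$ depends only on the other edges. By (\ref{e3}), the conditional expectation of $M_U(\{x\})$ given the exploration up to that time is $\lambda_U(C_k)$. Doob's maximal inequality gives, for all $n>0$,
$$
\P\big(\lambda_U(C_N)\ge n\big)\le \frac{\E[M_U(\{x\})]}{n}\le\frac{\deg(x)}{n}.
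$$
Together with (\ref{e1}), this shows that for every finite set $F$,
$$
\P(C_N\not\subset F)\le\frac{\deg(x)}{n}+n\sum_{C\ni x,\ C\not\subset F}w(C).
$$
The right-hand side does not depend on $U$. We let $U\uparrow V$, then $F\uparrow V$, then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $P_U(x)$ denote the pond of $x$ in $U$. Summing (\ref{e2}) over $C$ gives
\begin{equation}\label{e4}
\E\big[R_U(P_U(x))\big]=\sum_{x\in C\subset U}w(C).
\end{equation}
Identifying vertices lowers resistances. So if $G$ is transient, (\ref{e4}) is bounded by the resistance of $G$ between $x$ and infinity, and $\sum_{C\ni x}w(C)<\infty$. For $G=\Z^2$, this sum is finite by Proposition \ref{plane} below.

In both cases, Proposition \ref{crit} shows that each vertex $x$ lies in a finite maximal cluster $P(x)$. As soon as $U\supset P(x)$, this cluster is a pond of $U$, and the edges of $T_U$ with origin in it no longer depend on $U$.
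\end{proof}

\section{The resistivity of the planar quotient}

\begin{proposition}\label{plane}
On $\Z^2$, we have $\sum_{C\ni0}w(C)<\infty$.
\end{proposition}

By (\ref{e2}), the contribution of a given scale to this sum is at most the resistivity of the quotient at that scale, times the probability of seeing a pond of that size. Such a pond is a short circuit, which lowers the resistivity at the following scales. We shall see that the contributions are dominated by a telescoping sum. In this section, $\lesssim$ denotes an inequality up to a universal constant.

\subsection*{The subadditive quantity}

A square of level $j\ge0$ is a set $z+[0,2^j]^2$ with $z\in2^j\Z^2$. Its ponds are the ponds of the set of lattice points in its interior. We write $\av{\cdot}{S}$ for the Lebesgue average on a square $S$.

Let $\fff(S)$ be the space of continuous functions on $S$ that are bilinear on each unit square and constant on each pond of $S$. For $q\in\R^2$, let $v_{S,q}\in\fff(S)$ minimize $\av{|\nabla v-q|^2}{S}$. Thus $\nabla v_{S,q}$ is the orthogonal projection of $q$ on $\nabla\fff(S)$, and there is a symmetric matrix $0\le a(S)\le I$ such that
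$$
\av{\nabla v_{S,q}}{S}=a(S)q,\qquad \av{|\nabla v_{S,q}|^2}{S}=q\cdot a(S)q .
$$
At level $0$ we have $a(S)=I$. We use the Hilbert--Schmidt norm $|\cdot|$, which is increasing on nonnegative matrices. For $f\in\fff(S)$ we have $q\cdot\av{\nabla f}{S}=\av{\nabla v_{S,q}\cdot\nabla f}{S}$, so that
\begin{equation}\label{e5}
|\av{\nabla f}{S}|^2\le|a(S)|\,\av{|\nabla f|^2}{S}.
\end{equation}

Let $Q$ be a square of level $l$. For $j\le l$, we write $\mathrm{av}_j$ for the average over the squares $S\subset Q$ of level $j$. Each pond of $S$ lies in a pond of $Q$, so functions of $\fff(Q)$ restrict to functions of $\fff(S)$. Expanding the square, we get
\begin{equation}\label{e6}
\mathrm{av}_j\,\av{|\nabla v_{Q,q}-\nabla v_{S,q}|^2}{S}=q\cdot\big(\mathrm{av}_j\,a(S)-a(Q)\big)q .
\end{equation}
In particular, $a(Q)\le\mathrm{av}_j\,a(S)$.

The matrices $a(S)$ of a given level $j$ are independent and identically distributed. By the symmetries of the square, their mean is a scalar matrix $\ba_jI$. For $p\in\{2,8\}$, let $N_{j,p}=\E[|a(S)|^p]^{1/p}$. The sequences $\ba_j$, $N_{j,2}$ and $N_{j,8}$ are nonincreasing in $j$, so
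$$
\eta_j=(\ba_j-\ba_{j+1})+(N_{j,2}-N_{j+1,2})+(N_{j,8}-N_{j+1,8})
$$
is nonnegative and summable.

Let $a,a'$ be two independent copies of $a(S)$ at level $j$. Subadditivity, convexity and Clarkson's inequality give
$$
N_{j+1,p}^p\le\E\Big|\frac{a+a'}2\Big|^p\le N_{j,p}^p-2^{-p}\,\E|a-a'|^p .
$$
By Jensen's inequality, it follows that
\begin{equation}\label{e7}
\E|a(S)-\ba_jI|^p\lesssim N_{j,8}^{\,p-1}\,\eta_j,\qquad p\in\{2,8\}.
\end{equation}

\subsection*{Averages along a connected set}

Let $f$ be continuous on $Q$ and bilinear on unit squares. We put
$$
g_0(f)^2=\av{|\nabla f|^2}{Q},\qquad g_j(f)^2=\mathrm{av}_j\,|\av{\nabla f}{S}|^2\quad(1\le j\le l).
$$
We say that a probability measure $\mu$ on the lattice points of $Q$ is \emph{spread} if $\mu(S)\le100\cdot2^{j-l}$ for every $j\le l$ and every square $S$ of level $j$.

\begin{lemma}\label{trace}
If $\mu$ is spread, then $\displaystyle|\mu(f)-\av{f}{Q}|\lesssim2^l\sum_{j=0}^l2^{-(l-j)/2}g_j(f)$.
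\end{lemma}

\begin{proof}
Let $\omega(S)^2=\av{|f-\av{f}{S}|^2}{S}$. The multiscale Poincaré inequality (cf.\ \cite{AKM}, Chapter 1) states that
$$
\big(\mathrm{av}_i\,\omega(S)^2\big)^{1/2}\lesssim\sum_{j\le i}2^jg_j(f).
$$
We recall the argument. On a square $S$ of level $i$, solve $-\Delta\phi=f-\av{f}{S}$ with Neumann conditions. Then $\omega(S)^2=\av{\nabla\phi\cdot\nabla f}{S}$ and $\av{|\nabla^2\phi|^2}{S}\lesssim\omega(S)^2$. Expand $\nabla\phi$ in differences of its averages at consecutive levels. The term of level $j$ has norm $\lesssim2^j\omega(S)$, and for $j\ge1$ it only sees the averages of $\nabla f$ at level $j$. Minkowski's inequality then allows us to average over $S$.

For each lattice point $z\in Q$, choose nested squares $z\in S_0(z)\subset\cdots\subset S_l(z)=Q$, one at each level. Since $f$ is bilinear on $S_0(z)$, we have $|f(z)-\av{f}{Q}|\lesssim\sum_i\omega(S_i(z))$. As $\mu$ is spread,
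$$
\int\omega(S_i(z))\,d\mu(z)\le\Big(\sum_{S\text{ of level }i}\mu(S)\,\omega(S)^2\Big)^{1/2}\lesssim2^{(l-i)/2}\sum_{j\le i}2^jg_j(f).
$$
Summing over $i$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
Fix $l\ge3$. Let $A_l$ be the sum of $w(C)$ over the sets $C\ni0$ whose diameter for the sup norm lies in $[2^{l-3},2^{l-2})$. We shall prove that
\begin{equation}\label{e8}
A_l\lesssim\Delta_l,\qquad\text{where }\ \Delta_l=\sum_{j\le l}2^{-(l-j)/8}\eta_j .
\end{equation}
Since $\sum_l\Delta_l<\infty$, this proves the proposition.

Let $Q=[0,2^l]^2$, and let $U$ be the set of its interior lattice points. We write $\ba=\ba_l$ and $\Delta=\Delta_l$. In sums and maxima over $0\le j\le l$, we write $k=l-j$. Let $m_j$ be the maximum of $|a(S)|$ over the squares $S\subset Q$ of level $j$, and put
$$
Z=\max_j2^{-k/2}m_j .
$$
We call a pond of $Q$ \emph{large} if its diameter is at least $2^{l-3}$. Let $\eee$ be the event that there is a large pond.

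A large pond is connected, so for some coordinate it contains points $z_0,\ldots,z_n$, with $n=2^{l-3}$, on which this coordinate takes consecutive values. The uniform measures $\mu$ on $\{z_i:i\le n/3\}$ and $\mu'$ on $\{z_i:i\ge2n/3\}$ are spread. In that coordinate, their barycentres differ by at least $n/3$.

\medskip\noindent\emph{Step 1: the resistance of a large pond.}
Let $C$ be a large pond. Then $R_U(C)$ is the maximum of $f(C)^2$ over the lattice functions $f$ of energy $1$ that vanish outside $U$ and are constant on ponds. The bilinear interpolation of such a function belongs to $\fff(Q)$, and $\av{|\nabla f|^2}{Q}\lesssim4^{-l}$. By (\ref{e5}), $g_j(f)\lesssim2^{-l}m_j^{1/2}$. We apply Lemma \ref{trace} to $\mu$ and to the uniform measure on the lattice points of a side of $Q$. This gives
$$
R_U(C)\lesssim\Big(\sum_j2^{-k/2}m_j^{1/2}\Big)^2\lesssim Z .
$$
A set counted in $A_l$ has at least $4^l/2$ translates in $U$, and exactly $|C|$ translates containing $0$. By translation invariance and (\ref{e2}),
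\begin{equation}\label{e9}
A_l\le2\cdot4^{-l}\,\E\Big[\sum_{C\text{ large pond}}|C|\,R_U(C)\Big]\lesssim\E[Z;\eee].
\end{equation}

\medskip\noindent\emph{Step 2: a large pond is a short circuit.}
On $\eee$, let $q$ be the unit vector of the coordinate chosen above, and let $f(x)=v_{Q,q}(x)-\ba\,q\cdot x$. Since $v_{Q,q}$ is constant on the pond, $|\mu(f)-\mu'(f)|\gtrsim2^l\ba$.

On a square $S$ of level $j$, write $\nabla f=\nabla(v_{Q,q}-v_{S,q})+(\nabla v_{S,q}-\ba q)$. By (\ref{e5}) and (\ref{e6}),
$$
g_j(f)^2\lesssim\mathrm{av}_j|a(S)-\ba I|^2+m_jd_j,\qquad d_j=\mathrm{tr}\big(\mathrm{av}_j\,a(S)-a(Q)\big)\ge0 .
$$
This includes $j=0$, where $\nabla v_{S,q}=q$. Lemma \ref{trace} and the Cauchy--Schwarz inequality now give
\begin{equation}\label{e10}
\ba^2\,\mathbf 1_\eee\lesssim\sum_j2^{-3k/4}\Big(\mathrm{av}_j|a(S)-\ba I|^2+m_jd_j\Big).
\end{equation}

\medskip\noindent\emph{Step 3: moments.}
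The quantities $\eta_j$, $\ba_j-\ba$ and $N_{j,8}-N_{l,8}$ are all $\lesssim2^{k/8}\Delta$. By (\ref{e7}), $N_{l,8}\lesssim\ba+N_{l,8}^{7/8}\Delta^{1/8}$, and so $N_{l,8}\lesssim\ba+\Delta$. Hence
$$
N_{j,8}\lesssim\ba+2^{k/8}\Delta .
$$
There are $4^k$ squares of level $j$, so $\E[Z]\le\sum_j2^{-k/2}4^{k/8}N_{j,8}\lesssim\ba+\Delta$. If $\Delta\ge\ba$, this and (\ref{e9}) prove (\ref{e8}).

Suppose now that $\Delta<\ba$. Then (\ref{e7}) gives, for $S$ of level $j$ and $p\in\{2,8\}$,
\begin{equation}\label{e11}
\E|a(S)-\ba I|^p\lesssim2^{pk/8}\,\ba^{\,p-1}\Delta,\qquad\text{and also}\qquad\E[d_j]\lesssim2^{k/8}\Delta .
\end{equation}
Let $Z'$ be defined like $Z$, with $|a(S)-\ba I|$ in place of $|a(S)|$. Then $Z\le Z'+2\ba$, and
$$
\E[Z'^8]\lesssim\sum_j2^{-4k}\,4^k\,2^k\,\ba^7\Delta\lesssim\ba^7\Delta .
$$
Therefore $\E[Z;Z'>\ba]\lesssim\Delta$. On the event $\{Z'\le\ba\}$ we have $Z\le3\ba$ and $m_j\le3\cdot2^{k/2}\ba$. By (\ref{e10}) and (\ref{e11}),
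$$
\E\big[Z;\ \eee\cap\{Z'\le\ba\}\big]\lesssim\frac1\ba\sum_j2^{-3k/4}\big(2^{k/4}+2^{5k/8}\big)\,\ba\,\Delta\lesssim\Delta .
$$
With (\ref{e9}), this proves (\ref{e8}).
\end{proof}

\section{The forest on $\Z^d$}

Let $d\ge2$. Let $\ppp$ be the partition of $\Z^d$ into the maximal clusters $P(x)$, which are finite by Theorem \ref{thm1}. Let $G_\ppp$ be the quotient multigraph. We still call outlets the marks of the blocks of $\ppp$.

\begin{proposition}\label{wusf}
The graph $G_\ppp$ is almost surely transient. Its free and wired uniform spanning forests have the same law, and this is the conditional law of the set of unoriented outlets given $\ppp$.
\end{proposition}

\begin{proof}
In $G_\ppp$, identify to $\delta$ all the blocks that are not contained in $U$. The resulting graph is obtained from the quotient of $U$ by its ponds through further identifications. By (\ref{e4}), the mean resistance of $G_\ppp$ between $P(0)$ and infinity is thus at most $\sum_{C\ni0}w(C)<\infty$. This proves transience.

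The wired forest can be directed so that one edge leaves each block, by Wilson's algorithm rooted at infinity. So it has on average $\rho=\E[1/|P(0)|]$ edges per lattice site. The free forest has no cycle, so its number of edges inside a box $B$ is at most the number of blocks meeting $B$. The mean of this number is
$$
\sum_{x\in B}\E\big[1/|P(x)\cap B|\big]=(\rho+o(1))|B| .
$$
The free forest therefore has at most $\rho$ edges per site. Since it dominates the wired forest, the two have the same law.

Let $H$ be a finite connected induced subgraph of $G_\ppp$. For $U$ large, the vertices of $H$ are ponds of $U$ and have the same outlets. Given the ponds of $U$, the outlets form a uniform spanning tree, by Proposition \ref{law}. On the edges of $H$, its law lies between the wired and the free spanning trees of $H$ for the stochastic order. Local functions of $\ppp$ are almost sure limits of the same functions of the ponds of $U$. We conclude by letting $U\uparrow\Z^d$, and then $H\uparrow G_\ppp$.
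\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, i) and ii)]
The forest $T$ is obtained from the forest of outlets by replacing each vertex with a finite tree. So the two forests have the same number of components, with the same numbers of ends.

Root $G_\ppp$ at $P(0)$, and bias its law by $1/|P(0)|$. By translation invariance, this is a unimodular random rooted graph. Its mean degree is finite, because $b(C)\le2d|C|$. Hutchcroft \cite{H} proved that in a transient unimodular random rooted network, all components of the wired uniform spanning forest have one end almost surely. With Proposition \ref{wusf}, this gives i).

For $d=2$, choose a spanning tree in each block by a translation covariant rule, and contract it. This realizes $G_\ppp$, up to loops, as a simply connected unimodular random map with finite mean degree. Angel, Hutchcroft, Nachmias and Ray \cite{AHNR} proved that the free uniform spanning forest of such a map is almost surely connected. This gives ii).
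\end{proof}

We prove iii) for all $\alpha\ge0$ at once, with $\alpha=0$ standing for $T$. Let $z\in U$. For $\alpha=0$, let $\tau_U(x,z)$ be the probability that the exploration from $x$ reaches $z$ before leaving $U$. For $\alpha>0$, let it be the averaged probability that the Markov chain started at $x$ does so.

\begin{lemma}\label{bubble}
If $d\ge5$, then $\sum_x\tau_U(x,z)^2$ is bounded by a constant depending only on $d$.
\end{lemma}

\begin{proof}
We first show that $\tau_U(\cdot,z)=\E[h]$ for a random function $h:\Z^d\to[0,1]$ with the following properties. It vanishes outside $U$, it equals $1$ at $z$, and there are divergence-free weights $c_e\ge1$ such that
\begin{equation}\label{e12}
\sum_ec_e\,\varphi(h(\ue))\big(h(\ue)-h(\oe)\big)\le2d\,\varphi(1)\qquad\text{whenever }\varphi(0)=0\le\varphi(1).
\end{equation}

For $\alpha=0$ and $x\ne z$, the exploration from $x$ reaches $z$ if and only if the chain from $x$ in $U\setminus\{z\}$ ends at $z$. We take $c=1$, and for $h$ the harmonic function in the proof of Lemma \ref{ident}, with $C=\{z\}$. The function $\varphi(h)$ is constant on each pond, so the edges issued from a pond contribute zero to (\ref{e12}). Only the $2d$ edges leaving $z$ remain.

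For $\alpha>0$, we run Wilson's cycle popping \cite{W} in $U\setminus\{z\}$. Then $\tau_U(x,z)$ is the probability that the branch from $x$ in the final tree ends at $z$. Under the averaged law, the stacks of edges at the different vertices are independent Pólya sequences. Fix a possible collection of popped initial segments, and let $n_e$ be the number of times $e$ appears in it. As $n$ is a sum of cycles, it is divergence-free. By Pólya's rule, the probability of popping exactly these segments and ending with a given tree is
$$
(\text{a factor which does not depend on the tree})\times\prod_{e\text{ in the tree}}(\alpha+n_e).
$$
Given the popped segments, the final tree is thus the spanning tree of the Markov chain with weights $c=1+n/\alpha$. Let $h(x)$ be the probability that this chain, started at $x$, hits $z$ before leaving $U$. Then $\tau_U(\cdot,z)=\E[h]$. Moreover (\ref{e12}) holds, since $h$ is harmonic for $c$ on $U\setminus\{z\}$ and $c=1$ on the edges leaving $z$.

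Now take $\varphi(s)=\min(s,t)$ with $0<t\le1$, and let $\Phi$ be the primitive of $\varphi$ vanishing at $0$. Since $c$ is divergence-free, $\sum_ec_e\big(\Phi(h(\oe))-\Phi(h(\ue))\big)=0$. We add this to (\ref{e12}), and use
$$
\Phi(s')-\Phi(s)-\varphi(s)(s'-s)\ge\tfrac12\big(\varphi(s')-\varphi(s)\big)^2 .
$$
We obtain $\sum_e\big(\varphi(h(\oe))-\varphi(h(\ue))\big)^2\le4dt$. The Sobolev inequality of $\Z^d$, applied to $\varphi(h)$, then gives $t^2|\{h\ge t\}|^{(d-2)/d}\le C_d\,t$. Hence
$$
\sum_xh(x)^2=\int_0^12t\,|\{h\ge t\}|\,dt\le C_d'\int_0^1t^{1-\frac d{d-2}}\,dt,
$$
which is finite for $d\ge5$. We conclude by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, iii)]
As $U\uparrow\Z^d$, $\tau_U(x,z)$ increases to a limit $\tau(x-z)$, and $\tau\in\ell^2(\Z^d)$ by Lemma \ref{bubble}. We claim that
\begin{equation}\label{e13}
\P(x\text{ and }y\text{ are in the same tree})\le\sum_z\tau(x-z)\,\tau(y-z).
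\end{equation}

For $\alpha=0$, if $x$ and $y$ are in the same tree, then their explorations in $U$ meet for all large $U$. For $\alpha>0$, the walk is transient \cite{S2}, so $\lim_U\nu_U^{(\alpha)}$ exists and is given by Wilson's algorithm rooted at infinity. Then $x$ and $y$ can be in the same tree only if the two walks started from them in the same environment intersect.

In both cases, the first process only uses variables attached to the vertices that it visits. Until the second process reaches one of these vertices, it uses variables independent of the first. So the probability of meeting is the same as for two independent processes, and (\ref{e13}) follows.

The right-hand side of (\ref{e13}) tends to $0$ as $|x-y|\to\infty$. For every $n$, we can therefore choose $n$ vertices that lie in $n$ different trees with probability arbitrarily close to $1$. Hence there are almost surely infinitely many trees.
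\end{proof}

\end{document}
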